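\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{unremark}{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Principal minors and odd cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kenyon and Pemantle showed that the relations among the principal and odd
almost-principal minors of a matrix, all assumed nonzero, are generated by
translates of the hexahedron relation. We characterize the vectors of principal
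minors of complex matrices with no auxiliary minors and no genericity hypothesis,
by finding all minimal obstructions.

Encode a vector of length $2^n$ as a multiaffine polynomial. Beyond the known
conditions in four variables there are exactly two families of obstructions, both
built on a cycle and both in an odd number of variables. One extends an example of
Al Ahmadieh and Vinzant. The other is $x_1x_2+x_2x_3+\dots+x_nx_1+c$. In particular,
for even $n\ge6$ the relations of lower rank cut out the variety of principal minors.
\end{abstract}

\section{Introduction}

The correlations of a determinantal point process, the edge process of a planar
bipartite dimer model for instance, are the principal minors of its kernel. To
recognize such a process from its correlations one needs to know which vectors
$(p_S)_{S\subseteq[n]}$ are lists of principal minors. One would like the answer to
be local, involving a few indices at a time, and where it is not local one would
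like to know exactly what goes wrong.

Kenyon and Pemantle~\cite{KP} obtained a local answer by enlarging the set of
variables. They place the principal minors on the vertices of the $n$-cube and half
of the almost-principal minors on its square faces. When all these variables are
inverted, the ideal of relations is generated by one copy of the hexahedron relation
on each three-dimensional face. The ideal $J(V)$ of relations among nonzero
principal minors is then described implicitly, as the result of eliminating the
face variables.

For symmetric matrices locality survives the elimination. Holtz and
Sturmfels~\cite{HS} found the hyperdeterminantal relation in rank three, and
Oeding~\cite{Oed} proved that its translates under $\mathrm{SL}_2(\C)^n\rtimes S_n$
cut out the variety; see also~\cite{AV1,Leaf}. For general matrices the first
relations occur at $n=4$, where Lin and Sturmfels~\cite{LS} found $65$ generators of
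degree~$12$ (see also~\cite{BR}). Al Ahmadieh and Vinzant~\cite{AV2} gave a
criterion valid for all $n$, which again asks for the existence of auxiliary data,
namely generating functions for the almost-principal minors. They also showed that
no bounded rank suffices: for each odd $n\ge5$ they found a vector that satisfies
all translates of the relations of lower rank and is not a vector of principal
minors. The fibers of the principal minor map are now
understood~\cite{Loewy,CGGR}, and there are efficient reconstruction
algorithms~\cite{ACGGRS}. To our knowledge the minimal failures of locality have
not been determined for any $n\ge5$.

We determine them for every $n$. There are none when $n$ is even. When $n$ is odd
there are two kinds, which we call multiplicative and additive cycles. This is
Theorem~\ref{th:main} below. It carries out the elimination in the theorem of
Kenyon and Pemantle at the level of sets, and it applies whether or not some minors
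vanish. One consequence, Corollary~\ref{cor:main}, is that $J(V)$ is generated up
to radical by translates of the rank-four relations and of one further relation in
each odd rank. We do not find generators for the prime ideal itself.

The proof rests on a parity criterion, Theorem~\ref{th:parity}. Certain divisors on
the hypersurface defined by the generating polynomial have multidegrees that can be
read as graphs. A matrix exists exactly when the complete graph is a sum of these
graphs modulo~$2$. Nonexistence is therefore certified by a graph with an odd number
of edges, and for a minimal obstruction each certificate must visit every index.
Sections~\ref{sec:prime}--\ref{sec:end} turn this into an explicit formula for the
polynomial.

\section{Determinantal forms and two families of cycles}

Let $N$ be a set of $n$ indices. A \emph{form} on $N$ is a complex polynomial of
degree at most one in each $x_i$, $i\in N$. We regard it as homogeneous of degree
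one in each pair $(x_i,z_i)$, although we usually write $z_i=1$. Thus $x_i$ ranges
over $\PP^1$, setting $x_i=\infty$ in $f$ gives $\partial_if$, and a form in which
$x_i$ does not appear has the factor $z_i$. A multihomogeneous polynomial
\emph{involves} the indices in which it has positive degree; these make up its
\emph{support}. The supports of the irreducible factors of a nonzero form partition
$N$ and are called its \emph{blocks}. Notation such as $\beta(e,l,J)$ indicates a
form on $\{e,l\}\cup J$.

The group $\mathrm{GL}_2(\C)^n$ acts by changes of coordinates. Two forms are
\emph{equivalent} if they differ by such a change and a renaming of indices. A
\emph{specialization} assigns values in $\PP^1$ to some of the variables.

A form is \emph{determinantal} if it is the determinant of an $n\times n$ matrix
whose $i$th row is linear in $(x_i,z_i)$. Additional constant rows, in a larger
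square matrix, can be removed by column operations. The class is therefore closed
under specialization, as well as under equivalence and products in disjoint
variables. A vector $(p_S)$ with $p_\emptyset=1$ lists the principal minors of $A$
exactly when
$$f_p:=\sum_{S\subseteq N}p_S\prod_{i\notin S}x_i=\det(\diag(x)+A),$$
and such an $A$ exists exactly when $f_p$ is determinantal. By~\cite{LS}, the
determinantal forms make up a closed set $Z_n$, which is everything for $n\le3$ and
is defined by explicit equations of degree $12$ for $n=4$.

An \emph{obstruction} is a form that is not determinantal but becomes so whenever
one variable is specialized. For odd $n\ge5$, a \emph{multiplicative cycle} is a form
\begin{equation}\label{eq:M}
x_0\,g_1g_3\cdots g_{n-2}+g_2g_4\cdots g_{n-1},
\end{equation}
where $g_i$ is an irreducible form on $\{i,i+1\}$ for $i<n-1$, and $g_{n-1}$ is an
irreducible form on $\{n-1,1\}$. An \emph{additive cycle} is a form
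\begin{equation}\label{eq:A}
x_1x_2+x_2x_3+\dots+x_nx_1+c,\qquad c\in\{0,1\}.
\end{equation}
Since $n$ is odd, scalings and translations bring any polynomial
\begin{equation}\label{eq:Agen}
\sum_{i\in\Z/n}a_ix_ix_{i+1}+\sum_ib_ix_i+c,\qquad\text{all }a_i\ne0,
\end{equation}
to the shape~\eqref{eq:A}. In~\eqref{eq:M} we may arrange $g_i=x_i-x_{i+1}$ for
$i<n-1$. What remains is a M\"obius map up to conjugacy, so there is one parameter.

\begin{theorem}\label{th:main}
A form in $n\ge5$ variables is an obstruction if and only if $n$ is odd and the
form is equivalent to a multiplicative or an additive cycle.
\end{theorem}

The examples of~\cite[Section~8]{AV2} are the case $g_i=x_ix_{i+1}+1$
of~\eqref{eq:M}. The five-variable polynomial of~\cite[Example~3.2]{AV2}, introduced
there for another purpose, is equivalent to an additive cycle.

A \emph{relation of rank $m$} is a homogeneous polynomial vanishing on $Z_m$. Its
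\emph{translates} are its compositions with an equivalence followed by a
specialization of $n-m$ variables.

\begin{corollary}\label{cor:main}
A vector $(p_S)$ with $p_\emptyset=1$ is a vector of principal minors if and only if
every four-variable specialization of $f_p$ satisfies the Lin--Sturmfels relations,
and neither $f_p$ nor any specialization of it is equivalent to~\eqref{eq:M}
or~\eqref{eq:A}. Moreover $Z_n$ is cut out by the translates of the rank-four
relations and of one relation of each odd rank $m$ with $5\le m\le n$.
\end{corollary}

\begin{proof}
A form that is not determinantal is, or specializes to, an obstruction. This gives
the first statement. For the second we need a relation of rank $m$ that does not
vanish identically on the orbit of any obstruction in $m$ variables. Take $d$ larger
than the degrees of a generating set of the ideal of $Z_m$. On each such orbit some
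relation of degree $d-1$ is nonzero. Multiplying it by linear functions shows that
the relations of degree $d$ vanishing on the orbit have codimension at least two.
The orbits depend on at most one parameter, so a general relation of degree $d$ will do.
\end{proof}

\begin{unremark}
After a general change of coordinates, the coefficients of a cycle and the
quantities $p_{S\cup i}p_{S\cup j}-p_Sp_{S\cup ij}$ are all nonzero. Both families
are therefore present in the generic setting of~\cite{KP}, as vertex values for which
the hexahedron relations cannot be solved on the faces.
\end{unremark}

\section{A parity criterion}

In this section $f$ is an irreducible form, $n\ge3$, and $X\subset(\PP^1)^n$ is its
zero set. The Rayleigh difference
$\Delta_{jk}=\partial_jf\,\partial_kf-f\,\partial_j\partial_kf$ has degree two in
each index other than $j,k$. For any nonzero form it vanishes exactly when $j$ and
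$k$ lie in different blocks~\cite[Section~2]{AV2}. Hence irreducibility is preserved
when a variable $x_e$ is given a general value. We write $f\sm e$ for the result,
and similarly $f\sm\{e,l\}$.

We often single out an index $r$, the \emph{root}, and write $f=x_rP+Q$,
$h=-Q/P$ and $h_u=\partial_uh$.

\subsection{Modules and cuts}

Call $M\subseteq N$ a \emph{module} if $f=A_1B_1+A_2B_2$ with the $A_i$ forms on $M$
and the $B_i$ forms on $N\sm M$. A \emph{cut} is a partition of $N$ into two
modules, each with at least two elements. An irreducible form with no cut is
\emph{prime}. These notions, and the next two lemmas, are modeled on the
decomposition theory of graphs~\cite{Gallai,Cun}.

\begin{lemma}\label{lem:module}
A set $M$ not containing the root is a module if and only if the ratios $h_u/h_v$,
$u,v\in M$, depend only on the variables in $M$.
\end{lemma}

\begin{proof}
If $M$ is a module then $h$ depends on $x_M$ only through $A_1/A_2$. Conversely, let
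$y$ denote the other variables and put $\tau=h(x_M,y_0)$ for a general $y_0$. The
gradients of $h$ and $\tau$ in $x_M$ are parallel, so $h$ is algebraic over
$\C(\tau,y)$. Since $\tau$ has degree one in each variable, $\C(x_M,y)$ is purely
transcendental over $\C(\tau,y)$. Thus $h\in\C(\tau,y)$, and $h$ has degree one in
$\tau$. So $P$ and $Q$ are combinations of the numerator and denominator of $\tau$.
\end{proof}

\begin{lemma}\label{lem:uncross}
Let $A$ be a module of $f\sm l$ and $B$ a module of $f\sm m$, with $m\in A$. Suppose
that $A\cap B\ne\emptyset$ and $A\cup B\cup\{l\}\ne N$. If $l\in B$ then $A\cup B$
is a module of $f$. If $l\notin B$ then $A\cup B$ is a module of $f\sm l$ and
$A\cap B$ is a module of $f\sm m$.
\end{lemma}

\begin{proof}
Take the root outside $A\cup B\cup\{l\}$. The ratios $h_u/h_v$ within $A$ depend
only on $A\cup\{l\}$, and those within $B$ only on $B\cup\{m\}$. Ratios within
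$A\cup B$ are products of these. Apply Lemma~\ref{lem:module}.
\end{proof}

The next lemma adapts the classical construction of a determinantal representation
from a linear system; see~\cite{Beau}.

\begin{lemma}\label{lem:linear}
The form $f$ is determinantal if and only if there are nonzero rational functions
$u_i$ on $X$, $i\in N$, such that the $u_i$ and $x_iu_i$ span a space of dimension
at most $n$.
\end{lemma}

\begin{proof}
The condition concerns the planes $\langle u_i,x_iu_i\rangle$ and is invariant under
changes of coordinates. If $f=\det(\diag(x)+A)$, take a kernel vector $u$ on $X$.
Its entries are nonzero because the diagonal cofactors $\partial_if$ are.

Conversely, any $n-1$ coordinates are algebraically independent on $X$, so any $k$
of the planes span at least $k$ dimensions. By Rado's theorem on independent
transversals~\cite{Rado}, general vectors, one from each plane, are independent.
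So in general coordinates the $u_i$ are a basis, and $x_iu_i=-\sum_jA_{ij}u_j$ for
some $A$. The nonzero form $\det(\diag(x)+A)$ vanishes on $X$, hence is a constant
multiple of $f$.
\end{proof}

\begin{lemma}\label{lem:sum}
If $f$ has a cut and every $f\sm e$ is determinantal, then $f$ is determinantal.
\end{lemma}

\begin{proof}
Let $f=A_1(I)B_1(J)+A_2(I)B_2(J)$. The forms $A_1+yA_2$ and $B_2-yB_1$ are
equivalent to general specializations of $f$, so they are determinantal. The
function $y=B_2/B_1$ maps $X$ dominantly to both of their zero sets. Pull back the
two families given by Lemma~\ref{lem:linear}, each scaled so that $u_y=1$. Their
spans have dimensions at most $|I|+1$ and $|J|+1$, and both contain $1$ and $y$.
\end{proof}

\subsection{Divisors and their graphs}

Let $D\subset(\PP^1)^n$ be irreducible of codimension two. Its \emph{graph} $d(D)$
is the multigraph on $N$ in which the multiplicity of $jk$ is the number of points
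of $D$ over a general value of the other coordinates. This is the multidegree of
$D$, and it extends additively to algebraic cycles. A complete intersection of
hypersurfaces of multidegrees $a$ and $b$ has $a_jb_k+a_kb_j$ edges $jk$.

Let $E_r$ be the complete intersection $P=Q=0$. Its graph is twice the complete
graph $K_{N\sm r}$. Its components thus have multiplicity one or two; we call them
\emph{single} or \emph{double}. The graphs of the single components add up to zero
modulo~$2$. Every irreducible divisor of $X$ that is a cylinder in direction $r$ is
a component of $E_r$. We use three elementary facts.

\begin{enumerate}[(D1)]
\item If $jk$ is an edge of $D$ and $m\ne j,k$, then $D$ is a cylinder in direction
$m$, or one of $jm$, $km$ is an edge. This is the exchange property for
transcendence bases.
\item The components of $E_r$ with an edge at $j$ correspond bijectively, with
multiplicities, to the irreducible factors $q$ of $\Delta_{rj}$. The edge $jm$
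occurs $\deg_mq$ times. Indeed $\Delta_{rj}$ is the resultant of $P$ and $Q$ in
$x_j$, and over a general point of $q=0$ they have one common root.
\item Suppose $d(D)$ has no multiple edge. Then either $D$ lies in a fiber $x_e=c$,
and all its edges contain $e$, or $D$ \emph{survives}: it meets a general fiber in
an irreducible variety with graph $d(D)-e$. Irreducibility holds because conjugate
components would have equal graphs.
\end{enumerate}

A \emph{half} of $E_r$ is a set $U$ of components whose graphs add up to
$K_{N\sm r}$ modulo~$2$. The sum is then exactly $K_{N\sm r}$, and $E_r-U$ is also
a half.

\begin{theorem}\label{th:parity}
An irreducible form is determinantal if and only if $E_r$ has a half.
\end{theorem}

One configuration needs care in the proof, and we look at it first.

\begin{example}\label{ex:twist}
For $f=x_rx_jx_kx_l+1$, the cycle $E_r$ consists of six lines in the coordinates
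$j,k,l$, namely
$$L_{uv}=\{x_u=p_u^+,\ x_v=p_v^-\},\qquad u\ne v,$$
where $p_u^+=0$ and $p_u^-=\infty$. The graph of $L_{uv}$ is the edge $uv$, so there
are eight halves. Six are connected and come from matrices supported on a directed
$4$-cycle. The half $\{L_{jk},L_{kl},L_{lj}\}$ and its complement are disconnected.
\end{example}

For a general $f$ and a half $U$, call the triple $jkl$ \emph{twisted} if, for
general values of the other variables, $E_r$ consists of six such lines with
$p_u^+\ne p_u^-$, and $U=\{L_{jk},L_{kl},L_{lj}\}$. Exchanging $+$ and $-$ shows
that this depends neither on the order of the triple nor on the choice between $U$
and $E_r-U$. The following is an analogue of the triangle lemma for comparability
graphs~\cite{Gallai}.

\begin{lemma}\label{lem:twist}
If a half has a twisted triple, then $f$ has a cut.
\end{lemma}

\begin{proof}
Put $V=E_r-U$. By (D3), the $p_u^\pm$ are rational functions of the other
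variables, and the six lines are the general fibers of six single components, which
we denote by the same symbols. For $m$ outside the triple, $L_{uv}$ has the edge
$vm$ exactly when $p_u^+$ depends on $x_m$, and the edge $um$ exactly when $p_v^-$
does.

We first show that $x_m$ affects the points $p_u^\pm$ for at most one $u$. If
$p_j^+$ and $p_k^-$ both depended on $x_m$, then $L_{jl},L_{lk}\in V$ would share
the edge $lm$. Similarly $p_j^-$ and $p_k^+$ would give a repeated edge in $U$. So
if two indices are affected, all affected points have the same sign. Say $p_j^+$
and $p_k^+$ depend on $x_m$ and $p_l^-$ does not. Fix general values outside
$\{r,j,k,l,m\}$ and set $x_l=p_l^-$. The resulting nonzero form vanishes on both
$x_j=p_j^+(x_m)$ and $x_k=p_k^+(x_m)$. This is impossible, since it has degree one
in $x_m$.

Next suppose that a component contains both $jk$ and $km$. We claim that $mkl$ is
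twisted. By symmetry the component is $L_{jk}$, so $p_j^+$ depends on $x_m$ while
$p_k^\pm$ and $p_l^\pm$ do not. Fix general values outside $\{r,m,k,l\}$. Choose
coordinates in which $p_k^+=p_l^+=0$, $p_k^-=p_l^-=\infty$, and the equation
$x_j=p_j^+$ becomes $x_m=0$. Vanishing on $L_{kl}$, $L_{lk}$ and $L_{jk}$ gives, for
a suitable coordinate $x_r$,
$$P=x_kx_lx_m+F_1(x_m),\qquad Q=F_0(x_m).$$
So $E_r$ consists of $L_{kl}$, $L_{lk}$, the line $\{x_m=0,x_k=\infty\}$ of $U$, the
line $\{x_m=0,x_l=\infty\}$ of $V$, and the curve $\{x_m=c,P=0\}$, where $c$ is the
root of $F_0$. The lines are single, so $c\ne0$. The curve must supply the edge
$ml$ to $U$ and $mk$ to $V$, so it is reducible and equals $\{x_m=c,\ x_kx_l=0\}$.
The claim follows with $p_m^+=0$ and $p_m^-=c$.

Consider the graph of pairs $uv$ for which $uvl$ is twisted. Let $M$ be the vertex
set of its connected component containing $jk$. For an edge $uv$ in $M$ and
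$m\notin M$, the claim and (D1) show that both components of $E_r$ containing $uv$
are cylinders in direction $m$. Their two points determine the pencil
$\langle P,Q\rangle$ of forms in $x_u,x_v$, so $h_u/h_v$ does not depend on $x_m$.
By Lemma~\ref{lem:module}, $M$ is a module. It contains $j,k$ and omits $r,l$.
\end{proof}

\begin{lemma}\label{lem:dim}
Let $Y\subset(\PP^1)^m$ be reduced of pure codimension two, with every pair an edge
of its graph. The forms vanishing on $Y$ span at most $m+1$ dimensions, and at most
$m$ if some edge is multiple.
\end{lemma}

\begin{proof}
This is clear for $m=2$. Otherwise restrict to a general fiber $x_i=c$, with $i$
outside the chosen multiple edge if there is one. The kernel of restriction consists
of forms $(x_i-c)F$, where $F$ vanishes on the projection of $Y$ along $x_i$. That
projection contains hypersurfaces whose equations together involve all remaining
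indices. So $F$ is unique up to a scalar, and induction applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:parity}]
Suppose $f$ is determinantal. The locus where the rows other than the $r$th are
dependent lies in $E_r$, so it has the expected codimension two. By the
Thom--Porteous formula~\cite[Theorem~14.4]{Ful}, its class is the quadratic part of
$\prod_{i\ne r}(1-\eta_i)^{-1}$, where the hyperplane classes satisfy $\eta_i^2=0$.
This is $K_{N\sm r}$, so the locus is a half.

Conversely let $U$ be a half. Halves pass to general specializations, so by
induction and Lemma~\ref{lem:sum} we may assume $f$ prime. For $j\ne r$ let $g_j$ be
the product of the factors of $\Delta_{rj}$ that correspond to components of $U$.
It is a form on $N\sm\{r,j\}$. If every $g_j$ vanishes on $U$, then $P$, $Q$ and all
$g_j$, $x_jg_j$ span at most $n$ dimensions by Lemma~\ref{lem:dim}. Since $Q=-x_rP$
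on $X$, Lemma~\ref{lem:linear} finishes the proof.

Suppose instead that $g_j$ does not vanish on some $D\in U$. Then $D$ is a cylinder
in direction $j$. Let $kl$ be an edge of $D$, fix general values outside
$\{r,j,k,l\}$, and move $D$ to $x_k=x_l=\infty$. Then $f=x_kF_1+x_lF_2+F_0$, where
the $F_i$ are forms on $\{r,j\}$, or $2\times2$ matrices. Now
$\Delta_{rj}=-\det(x_kF_1+x_lF_2+F_0)$ has total degree at most two, and its factor
$g_j$ contains the monomial $x_kx_l$. So they are proportional as affine
polynomials. Hence $F_1$ and $F_2$ have rank one and $F_1+F_2$ has rank two. In
suitable coordinates
$$f=x_rx_jx_k+x_l+bx_r+cx_j,\qquad g_j=x_kx_l-bc.$$
If $(b,c)\ne(0,0)$, the component $(x_k,x_l)=(-b/x_j,-cx_j)$ corresponds to a factor
of $g_j$. It then lies in $U$ and repeats the edge $kl$. So $b=c=0$, and $U$
consists of $D$, $\{x_j=x_l=0\}$ and $\{x_j=\infty,x_k=0\}$. The triple $jkl$ is
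twisted, contrary to Lemma~\ref{lem:twist}.
\end{proof}

Note that when $U$ comes from $\diag(x)+A$, the $(r,j)$ cofactor vanishes on $U$ and
is therefore $g_j$ up to a scalar. The $(j,r)$ cofactor is the complementary factor
of $\Delta_{rj}$, by the Desnanot--Jacobi identity.

\subsection{Uniqueness}

We quote a theorem of Chatterjee, Ghosh, Gurjar and Raj~\cite[Theorem~1.1]{CGGR},
which extends one of Loewy~\cite{Loewy}. Two irreducible matrices with the same
principal minors are related by transposition, diagonal similarity, and a sequence
of moves
$$\begin{pmatrix}M&pq^T\\uv^T&M'\end{pmatrix}\longmapsto
\begin{pmatrix}M&pu^T\\qv^T&M'^T\end{pmatrix}.$$
Here $p,q,u,v$ are vectors, and the block structure comes from a partition of the
indices into two sets of size at least two. Such a partition is a cut of
$\det(\diag(x)+A)$.

\begin{lemma}\label{lem:unique}
Let $f=\det(\diag(x)+A)$ be irreducible.
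\begin{enumerate}[(i)]
\item If no cut separates $j$ from $k$, the $(j,k)$ and $(k,j)$ cofactors are
determined by $f$, up to scalars and order.
\item If $f$ is prime, a nonempty set of components of $E_r$ whose graphs add up to
zero modulo~$2$ is the set of all single components.
\end{enumerate}
\end{lemma}

\begin{proof}
A move preserves one diagonal block of $(\diag(x)+A)^{-1}$ and transposes the other.
This gives (i). For (ii), work in general coordinates. The proof above attaches to
each half $U$ a matrix whose kernel vector, normalized by $u_r=P$, spans the forms
vanishing on $U$. By the last assertion of Lemma~\ref{lem:dim}, different halves
give different spans, hence matrices that are not diagonally similar. So there are
at most two halves. They are $U$ and $E_r-U$; if these coincide, all components are
double and there is no other half. Finally, the symmetric difference of $U$ with a
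set as in (ii) is a half.
\end{proof}

\subsection{Balanced graphs}

Two multigraphs are \emph{orthogonal} if the number of common edges, with
multiplicity, is even. A simple graph $H$ on $N$ is \emph{balanced} if its degrees
are even and it is orthogonal to the graph of every divisor of $X$. It is
\emph{odd} if its number of edges is odd.

\begin{lemma}\label{lem:bal}
Let $H_0$ be a simple graph on $N\sm r$ orthogonal to all components of $E_r$.
Joining $r$ to its vertices of odd degree gives a balanced graph of the same parity.
Consequently $f$ is determinantal if and only if it has no odd balanced graph.
\end{lemma}

\begin{proof}
Let $\pi$ forget $x_r$, and let $D\subset X$ be an irreducible divisor not in $E_r$.
Since $\pi$ embeds $X\sm E_r$ as an open set, the hypersurface $\pi^{-1}\pi(D)$ cuts
$X$ in $D$ plus components of $E_r$. If its multidegree is $a$, the intersection has
$a_j+a_k$ edges $jk$, so it is orthogonal to any graph with even degrees. Hence $D$
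is orthogonal to the new graph. An even number of edges was added. The last
statement is Theorem~\ref{th:parity} and linear duality over $\mathbb F_2$.
\end{proof}

\begin{proposition}\label{prop:if}
Multiplicative and additive cycles are obstructions.
\end{proposition}

\begin{proof}
For~\eqref{eq:M}, as in~\cite{AV2}, $\Delta_{01}$ is $g_2\cdots g_{n-2}$ times an
irreducible form on $\{n-1,2\}$. These supports make an odd cycle, so $\Delta_{01}$
is not a product of two forms and $f$ is not determinantal.

For~\eqref{eq:A} we show that the $n$-cycle is balanced. The blocks of $f$ at
$x_i=\infty$ are $\{i-1,i+1\}$ and singletons, so all divisors at infinity are
orthogonal to it. The finite part of $E_n$ is given by $x_{n-1}=-x_1$ and
$$x_1x_2+\dots+x_{n-3}x_{n-2}-x_{n-2}x_1+c=0.$$
This polynomial is irreducible because the graph of its quadratic part is not
bipartite. So there is just one more component, and it is single. It is orthogonal
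to the cycle because the single components add up to zero.

For the specializations we use two constructions. First, the determinant of a square
matrix of forms $g_{uv}(x_u,y_v)$ is determinantal. Up to sign it is the determinant
of the linear system
$$w_v\wedge(y_v,1)=0,\qquad\sum_vg_{uv}(x_u,w_v)=0$$
in unknowns $w_v\in\C^2$. This covers~\eqref{eq:M} with $x_0$ specialized, and also
with $x_i$ specialized, when $x_0$ takes the place of $x_i$ on the cycle. Second,
$\sum_{u,v\ge0}B_{uv}x_uy_v$ with $x_0=y_0=1$ is determinantal, by the system
$$w_v=y_vw_0,\qquad w'_u=x_u\sum_{v\ge0}B_{uv}w_v\quad(u,v\ge1),\qquad
\sum_{u\ge1}w'_u+\sum_{v\ge0}B_{0v}w_v=0.$$
Since a path is bipartite, this covers the specializations of~\eqref{eq:A}.
\end{proof}

\section{Specializing an obstruction}\label{sec:prime}

From now on $f$ is an obstruction with $n\ge5$. It is irreducible, because proper
factors would be specializations, and it is prime by Lemma~\ref{lem:sum}.

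Call a form \emph{thin} if no component of any $E_r$ has a multiple edge. By (D2)
the irreducible factors of its Rayleigh differences are then forms. Irreducible
determinantal forms are thin by Theorem~\ref{th:parity}, and $f$ is thin too.
Indeed, a double edge $jk$ means that the two base points of $\langle P,Q\rangle$ in
$x_j,x_k$ are conjugate, so their discriminant has a factor of odd multiplicity. If
that factor involves $x_l$, a general specialization to $\{r,j,k,l\}$ is not thin.

By Lemma~\ref{lem:bal} and (D3), applied to $f$ and to each $f\sm e$, we obtain:
\begin{equation}\label{eq:span}
\text{$f$ has odd balanced graphs, and none of them has an isolated vertex.}
\end{equation}

\subsection{One variable}

A \emph{net} on $I$ is a three-dimensional space of forms on $I$ with no common
factor. It defines a rational map $\phi$ to $\PP^2$. The map is dominant, since its
image contains a line and spans the plane. Call the net \emph{exceptional} if the
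general fiber of $\phi$ is reducible. A net on two indices is exceptional exactly
when it has no base point, and $\phi$ is then $\chi(x,y)=(1,x+y,xy)$ in suitable
coordinates.

\begin{lemma}\label{lem:net}
\begin{enumerate}[(i)]
\item Suppose a net is not exceptional and $x_0P+Q$ is determinantal for general
members $P,Q$. Then $K_I$ is a sum modulo~$2$ of graphs of codimension-two
components of the base locus.
\item For an exceptional net, $\phi=\chi(\tau_1,\tau_2)$ in a suitable basis, where
$\tau_1,\tau_2$ are nonconstant ratios of forms on complementary subsets of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The cycle $P=Q=0$ consists of base components and one reduced irreducible fiber.
Its graph is even, so the graph of the fiber lies in the span of the others. Apply
Theorem~\ref{th:parity}.

(ii) Let $L$ be the algebraic closure of $\C(\phi)$ in $\C(x_I)$; it is a proper
extension. For each $j\in I$ there is a $k$ such that $\phi$ stays dominant when the
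variables other than $x_j,x_k$ are given general values. This restriction has degree
at most two and factors through the cover defined by $L$. So it is a copy of $\chi$,
and its branch conic is the branch curve of $L$, whatever the choices made. Pick a
basis in which the conic is $\phi_1^2=4\phi_0\phi_2$. General coordinate lines map
to tangents of the conic, so $\phi_1^2-4\phi_0\phi_2$ is a square on general lines
in every coordinate direction, and hence is a square. By Gauss's lemma
$\phi_0\xi^2-\phi_1\xi+\phi_2$ splits into two factors linear in $\xi$, whose
coefficients are forms on complementary sets.
\end{proof}

\begin{lemma}\label{lem:one}
Let $g$ be prime and thin, and let $(I,J)$ be a cut of $g\sm e$. Then
$$g=\alpha(I)\beta(e,J)+\gamma(e,I)\delta(J).$$
The form $\alpha$ and the coefficients of $\gamma$ in $x_e$ span a net on $I$, and
$\delta,\beta$ likewise give a net on $J$. If either net is exceptional, then in
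suitable coordinates
\begin{equation}\label{eq:five}
g=(x_1-x_e)(x_2-x_e)-(x_3-x_e)(x_4-x_e),\qquad I=\{1,2\},\ J=\{3,4\},
\end{equation}
and $g$ is determinantal.
\end{lemma}

\begin{proof}
View $g$ as a pencil of rank-two matrices, with rows and columns indexed by the
monomials on $I$ and on $J$. Since $g$ is prime, both the column space and the row
space vary with $x_e$. The $2\times2$ minors have degree two, so each space has a
Pl\"ucker vector of degree one. The spaces are therefore
$\langle\alpha,\gamma\rangle$ and $\langle\delta,\beta\rangle$, with $\alpha,\delta$
constant and $\gamma,\beta$ linear in $x_e$. The term $\gamma\beta$ has too high a
degree to occur, and the term $\alpha\delta$ can be absorbed. This gives the formula.
It can be rewritten as $g=\det[\phi(x_I),\psi(x_J),w(x_e)]$, where $\phi,\psi$ are
the maps of the two nets and $w$ parametrizes a line.

Suppose $\phi=\chi(\tau_1,\tau_2)$. The supports of the $\tau_i$ are modules of $g$,
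hence singletons, so $\phi=\chi(x_1,x_2)$. The divisors $\phi=\psi$ and $\phi=w$ are
cylinders containing the edge $12$ twice. By thinness they split, so $\psi$ and $w$
also factor through $\chi$. As before $\psi=\chi(x_3,x_4)$, and we may take
$w=\chi(x_e,\infty)$. This is~\eqref{eq:five}. A half of $E_e$ is given by
$\{x_1=x_3,\ x_2=x_4\}$, $\{x_1=x_3=\infty\}$ and $\{x_2=x_4=\infty\}$.
\end{proof}

\begin{proposition}\label{prop:prime}
Every $f\sm e$ is prime.
\end{proposition}

\begin{proof}
Otherwise apply Lemma~\ref{lem:one} to $f$; neither net is exceptional. Let $H$ be
balanced. Specializing the variables in $J$ gives a general pencil of the net on
$I$, and the base locus of that net lies in $X$. By Lemma~\ref{lem:net}(i), $H$ has
an even number of edges inside $I$. The same holds for $J$. The number of edges
between $I$ and $J$ is even because $X$ contains $\{\alpha=\delta=0\}$. The degree
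of $e$ is even too. So $H$ is even, contradicting~\eqref{eq:span}.
\end{proof}

\subsection{Two variables}

Let $(I,J)$ be a cut of $f\sm\{e,l\}$, and put $s=x_e$, $t=x_l$. Over $\C(s,t)$ we
have $f=A_1B_1+A_2B_2$. Let $\cA=\langle A_1,A_2\rangle$ and
$\cB=\langle B_1,B_2\rangle$.

\begin{lemma}\label{lem:two}
Each of $\cA$ and $\cB$ depends on both $s$ and $t$, and its primitive Pl\"ucker
vector has bidegree $(1,1)$. For $j\in I$ and $k\in J$ we have
$\Delta_{jk}=W_jW_k$ up to a scalar. Here $W_j$ is proportional over $\C(s,t)$ to
$A_1\partial_jA_2-A_2\partial_jA_1$, has degree one in $s$ and in $t$, and has
degree two in each index of $I\sm j$; similarly for $W_k$.

If $\cA$ has a basis of polynomials whose bidegrees in $(s,t)$ add up to $(1,1)$,
then the coefficients of $f$ in that basis are polynomials.
\end{lemma}

\begin{proof}
If $\cA$ or $\cB$ did not depend on $t$, then $f\sm e$ would have a cut; likewise
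for $s$. The second exterior power of the matrix of $f$ has bidegree $(2,2)$ and is
a polynomial multiple of the product of the two Pl\"ucker vectors. This gives the
bidegrees. The Wronskians are linear in these vectors, and expanding $\Delta_{jk}$
gives their product. Finally, the wedge of the given basis is primitive, so it
vanishes at finitely many points of $\PP^1\times\PP^1$. The coefficients of $f$ are
regular elsewhere, hence everywhere.
\end{proof}

\section{Odd pairs}\label{sec:pairs}

In this section $n\ge6$, and $f$ is not equivalent to a multiplicative cycle.

\subsection{Neighborhoods in balanced graphs}

A value $c$ of $x_e$ \emph{separates} $j$ and $k$ if they lie in different blocks of
$f|_{x_e=c}$. This means that $x_e-c$ divides $\Delta_{jk}$, so at most two values
separate a given pair. The \emph{block graph} of two values $c\ne c'$ is the
bipartite multigraph whose vertices are the blocks at $c$ and at $c'$, each index in
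$N\sm e$ being an edge between its two blocks.

A block graph has no cycle of length greater than two. Otherwise, move $c,c'$ to
$0,\infty$ and give general values to the variables off the cycle, except $x_e$.
The result is a multiplicative cycle, which by Proposition~\ref{prop:if} would have
to be $f$ itself.

\begin{lemma}\label{lem:nbd}
The neighborhoods of $e$ in balanced graphs are exactly the subsets of $N\sm e$ that
meet every block of every $f|_{x_e=c}$ in an even number of elements. This
$\mathbb F_2$-space is spanned by pairs. The parity of a balanced graph is a nonzero
linear function of the neighborhood of $e$.
\end{lemma}

\begin{proof}
An irreducible factor of $f|_{x_e=c}$ defines a divisor of $X$ whose graph is the
star from $e$ to its block. So the condition is necessary. For sufficiency, let
$Z\subseteq N\sm e$ meet every neighborhood evenly; we must show that $Z$ is a sum
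of blocks. Choose a root $r\ne e$. Since $N\sm e$ is a block for general $c$, we may
assume $r\notin Z$. By Lemma~\ref{lem:bal}, the star from $e$ to $Z$ is the sum of
the graphs of a set of components of $E_r$. Those that survive add up to zero in
$f\sm e$. By Proposition~\ref{prop:prime} and Lemma~\ref{lem:unique}(ii), after
adding the set of all single components if necessary, none survives. The components
then lie in fibers of $x_e$, and their graphs are stars from $e$ to blocks.

If pairs do not span, there is a nonempty neighborhood $Y$ in which any two elements
are separated by some value. Let $c$ split $Y$. Its blocks meet $Y$ evenly, so a
second value $c'$ splits $Y$ too. In their block graph the edge set $Y$ has even
degrees and no cycle longer than two, so each class of parallel edges in $Y$ has
even size. As $Y$ is not a star, two classes have no common endpoint. No third value
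separates an element of one class from an element of the other. Hence no value
splits either class, a contradiction.

Two balanced graphs with the same neighborhood of $e$ differ by one in which $e$ is
isolated. The last statement now follows from~\eqref{eq:span}.
\end{proof}

Thus each $e$ has an \emph{odd pair}: a pair $\{j,k\}$ that is the neighborhood of
$e$ in an odd balanced graph. The rest of this section proves the following.

\begin{proposition}\label{prop:local}
Let $j$ belong to an odd pair at $e$. There are indices $a,l$ such that, in suitable
coordinates and with $J=N\sm\{e,j,a,l\}$,
\begin{equation}\label{eq:local}
f=(x_a-x_e)(x_j-x_l)\,\delta(J)+g(j,a)\,\beta(e,l,J).
\end{equation}
\end{proposition}

\subsection{Splits}

Fix $e$, an odd pair $\{j,k\}$, and an odd balanced graph $H$ in which $e$ has these
neighbors. Let $q,q'$ be the two irreducible factors of $\Delta_{jk}$ that involve
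$e$, counted with multiplicity. No value of $x_e$ separates $j$ and $k$, so neither
has support $\{e\}$.

\begin{lemma}\label{lem:Y}
Let $Y\subseteq N\sm\{j,k\}$ contain $e$ and meet the support of every irreducible
factor of $\Delta_{jk}$ evenly. Then $|Y|$ is odd and $Y=N\sm\{j,k\}$. In particular
$\supp q\cap\supp q'=\{e\}$.
\end{lemma}

\begin{proof}
By (D2), the star from $j$ to $Y$ is orthogonal to the components of $E_k$. It
extends to a balanced graph in which $e$ has neighbors $j,k$. That graph is odd, so
it has no isolated vertex. For the last statement consider $Y=\{e,a\}$, with $a$ a
second common index.
\end{proof}

Let $R$ be the set of $l\notin\{e,j,k\}$ such that $\{e,l\}$ is neither $\supp q$
nor $\supp q'$. It is nonempty because $n\ge6$. A \emph{split} at $l\in R$ is a cut
$(I,J)$ of $f\sm\{e,l\}$ with $j\in I$ and $k\in J$. We call $I$ its $j$-side and
$J$ its $k$-side. By Lemma~\ref{lem:two}, the nonempty sets $\supp q\sm\{e,l\}$ and
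$\supp q'\sm\{e,l\}$ lie on opposite sides of any split at $l$.

\begin{lemma}\label{lem:split}
There is a split at every $l\in R$.
\end{lemma}

\begin{proof}
Work in general coordinates, and choose matrices for $f\sm e$ and $f\sm l$. Let $U$
be the half of $E_k$ given by the first, viewed as a set of surviving components for
$f$. The components $D,D'$ corresponding to $q,q'$ survive, and only they contain
$ej$. The edges of $H$ avoiding $k$ are odd in number, and $U$ covers each of them
once, except perhaps $ej$. Since $H$ is orthogonal to $U$, both or neither of
$D,D'$ lie in $U$. So in the first matrix $q$ and $q'$ divide the same one of the
$(j,k)$ and $(k,j)$ cofactors. In the second they divide different ones, because
both involve $e$.

Schur complements give two matrices for $f\sm\{e,l\}$, whose cofactors are the
specializations of these. There $q$ and $q'$ remain nonconstant factors of
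multiplicity one. By Lemma~\ref{lem:unique}(i), some cut separates $j$ from $k$.
\end{proof}

A split is \emph{short at $j$} if its $j$-side is $\{j,a\}$ with $\{e,a\}$ the
support of $q$ or $q'$. Shortness at $k$ is defined in the same way.

\begin{lemma}\label{lem:short}
If the split $(\{j,a\},J)$ at $l$ is short at $j$, then~\eqref{eq:local} holds.
\end{lemma}

\begin{proof}
Use the notation of Lemma~\ref{lem:two}, and take $q=x_a-s$. Then
$W_j=(x_a-s)\rho(x_a,t)$ for a form $\rho$. A root of $W_j$ in $x_a$ is a value at
which some member of $\cA$ vanishes identically. So $\cA$ has a basis
$$(x_a-s)\,m_1,\qquad\rho(x_a,t)\,m_2,$$
where each $m_i$ is a linear form in $x_j$ whose coefficients are coprime
bihomogeneous polynomials in $s,t$. Let $[m_1,m_2]$ be their determinant. Comparing
the two Wronskians of this basis gives
$$W_a=\kappa\,m_1m_2,\qquad\kappa\,[m_1,m_2]=\pm\rho(s,t),$$
and $\kappa(s,t)$ is a polynomial by Gauss's lemma. Each of $s,t$ occurs in exactly
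one of $\kappa,m_1,m_2$. The base points of $\cA$ are
$$\pi_1=\{x_a=s,\ m_2=0\},\qquad\pi_2=\{\rho=0,\ m_1=0\}.$$

Lemma~\ref{lem:one} applies to $f\sm e$ and $f\sm l$. We claim that none of the
resulting nets is exceptional. Otherwise $J=\{k,a'\}$, and for general $s,t$ the
form $f$ is a sum of two products of four linear forms. Up to a scalar,
$\Delta_{jk}$ is then the product of the two forms in $x_a$ and the two in $x_{a'}$.
Suppose the two in $x_a$ do not depend on $t$. Then
$f\sm e=\ell_1(x_a)P_1+\ell_2(x_a)P_2$, where the blocks of each $P_i$ are
singletons, except perhaps one pair containing $l$. One of $j,k,a'$ is a singleton
block of both, and with $a$ it gives a cut of $f\sm e$. Hence $\rho$ is irreducible.
In the same way $W_k$ has an irreducible factor involving $a'$ and $l$. If that
factor is $q'$, then $Y=\{e,a,l\}$ contradicts Lemma~\ref{lem:Y}. If not,
$Y=\{e,a,l,a'\}$ does. The claim follows.

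So both nets on $\{j,a\}$ have a base point. That is, one of $\pi_1,\pi_2$ is
independent of $t$, and one is independent of $s$. The latter must be $\pi_2$, so
$m_1$ does not involve $s$.

Suppose $m_1$ involves $t$. Take $m_1=x_j-t$, and write $\kappa m_2=g(x_j,s)$, so
that $\rho(s,t)=\pm g(t,s)$. The polynomial
$g(t,x_a)g(x_j,s)-g(t,s)g(x_j,x_a)$ is a constant multiple of $(x_a-s)(x_j-t)$.
Hence $\cA$ has the basis $(x_a-s)(x_j-t)$, $g(x_j,x_a)$, and Lemma~\ref{lem:two}
gives~\eqref{eq:local}.

It remains to exclude a constant $m_1$, say $m_1=z_j$. Up to sign,
$\kappa m_2=\rho(s,t)x_j-b(s,t)$ for a form $b$. Then $\cA$ has the basis $x_a-s$,
$\rho(x_a,t)x_j-b(x_a,t)$, and
\begin{equation}\label{eq:prod}
f=(x_a-s)\,\beta(l,J)+\bigl(\rho(x_a,t)x_j-b(x_a,t)\bigr)\,\delta(e,J).
\end{equation}

\emph{Case 1: $\rho$ is irreducible.} Take $\rho=x_a-t$. Then $\pi_2$ depends on
$t$, so $m_2$ does not, and $\kappa$ does. As $\kappa$ divides $s-t$, the form $m_2$
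is constant, and we may take $m_2=x_j$ and $b=0$. In the block graph of
$x_j=0,\infty$, the edge $a$ joins $\{a,e\}$ to $\{a,l\}$ and has no parallel edge.
It is therefore a bridge. Deleting it divides the other edges into sets $S\ni e$ and
$S'\ni l$ with no common vertex. Both are modules of $f\sm a$, and the larger gives
a cut. This contradicts Proposition~\ref{prop:prime}.

\emph{Case 2: $\rho$ is reducible.} Take $\rho=z_az_l$. Subscripts $t$ will denote
derivatives; $b_t\ne0$ because $\cA$ depends on $t$. We have
$$\Delta_{lj}=z_a\,\delta\,F,\qquad F=(x_a-s)\beta_t-b_t(x_a)\,\delta.$$
Also $X$ contains $\{x_j=x_a=\infty\}$ and $\{x_j=x_l=\infty\}$, so $ja,jl\notin H$.

The components of $E_l$ corresponding to factors of $z_a\delta$ lie in $x_j=\infty$,
and their graphs are stars at $j$. Suppose at most one irreducible factor of $F$
fails to divide $z_a\delta$. Delete from $H$ all edges at $l$ and at $j$. The result
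is odd, and is orthogonal to all components of $E_l$ except perhaps one single
component. Since the single components add up to zero, it is orthogonal to that one
too. By Lemma~\ref{lem:bal} this contradicts~\eqref{eq:span}.

So $F$ has two such factors, and one of them does not involve $a$. Setting $x_a=s$
shows that it divides $b_t(s)\delta$, so it is $b_t(s)$. At the root $c$ of $b_t$,
the equation $F=0$ says that $\beta_t$ and $\delta|_{s=c}$ are proportional. Thus
the pencils on $J$ given by $\beta$ and $\delta$ share a member. Each is
two-dimensional by Lemma~\ref{lem:two}, and they differ because $f$ is prime. They
span a net, which is the net on $J$ of $f\sm e$ and so is not exceptional. A general
pencil in it arises from~\eqref{eq:prod} by specializing $x_a,s,t$. By
Lemma~\ref{lem:net}(i), $H$ has an even number of edges inside $J$.

Let $\nu_i$ count the edges of $H$ from $i$ to $J$. We know that $\nu_e=1$, that
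$ej\in H$, and that $ea,el,ja,jl\notin H$. Orthogonality to
$\{x_a=s,\ \delta=0\}$ shows that $\nu_a$ is odd. Since degrees are even,
$al\in H$, and $\nu_j,\nu_l$ are odd. The number of edges not inside $J$ is
$2+\nu_e+\nu_j+\nu_a+\nu_l$, which is even. So $H$ is even, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
We show that there is a split short at $j$ and a split short at $k$. We apply
Lemma~\ref{lem:uncross} to the prime form $f\sm e$. Let $(I,J)$ be a split at $l$,
let $m\in I\cap R$, and let $(I',J')$ be a split at $m$.

(a) \emph{If $l\in I'$, then $J\cap J'=\{k\}$ and $|J'|<|I|$.} Indeed $I\cup I'$ is
a module of $f\sm e$, so its complement is $\{k\}$. Then
$J'\sm k\subseteq I\sm\{j,m\}$.

(b) \emph{If $l\in J'$ and $I$ is a $j$-side of least size, then $|I|=2$.} The set
$I\cap I'$ is a module of $f\sm\{e,m\}$, so by minimality it is $\{j\}$. Thus
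$I'\sm j\subseteq J$. If $I\cap J'=\emptyset$ then $I=\{j,m\}$. Otherwise $I\cup J'$
is a module of $f\sm e$, so its complement $I'\sm j$ is a singleton and
$|I|\le|I'|=2$.

(c) \emph{If some $j$-side has two elements, then some split is short at $j$.} Let
$I=\{j,a\}$ be a side at $l$, with $\supp q\sm\{e,l\}=\{a\}$. We are done unless
$\supp q=\{e,a,l\}$. In that case $a\in R$; take $m=a$. By (a), $l\in J'$, and so
$\supp q'\sm e\subseteq I'$. The module $I\cup I'$ of $f\sm\{e,l\}$ meets both
supports, so it is not a side of a split. Hence $N=\{e,j,a,l,k\}\cup Y$, where
$Y=I'\sm j$.

Use the root $k$ for $f\sm e$, and put $\theta=h_y/h_{y'}$ for $y,y'\in Y$. Since
$I'$ is a side at $a$, $\theta$ does not depend on $x_l$. Since $I$ is a side at
$l$, the function $h$ depends on $x_j,x_a$ only through one function of
$x_j,x_a,x_l$, and so $h_a\,\partial_j\theta=h_j\,\partial_a\theta$. But $h_j/h_a$
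depends on $x_l$, because $f\sm e$ is prime. Therefore
$\partial_j\theta=\partial_a\theta=0$, and $Y$ is a module of $f\sm e$. So $|Y|=1$
and $(I',J')$ is short at $j$.

The same statements hold with $j$ and $k$ exchanged. A side with at least three
elements meets $R$, since $q$ and $q'$ lie on opposite sides. By (a) and (b), a side
of least size among all sides has two elements. Say it is a $j$-side. By (c) and
Lemma~\ref{lem:short} we obtain a short split $(\{j,a\},J)$ at some $l$, with the
formula~\eqref{eq:local}. Its Wronskian $W_a$ has the factor $x_j-x_l$, which
therefore divides $\Delta_{au}$ for all $u\in J$.

We claim that $l\in I'$ for every split $(I',J')$ at an index $m\ne l$. Note that
$m\in J$, as $a\notin R$. If $l\in J'$, then (a) with $j$ and $k$ exchanged gives
$a\in J'$, so $I'$ contains some $u\in J$. By Lemma~\ref{lem:two}, no irreducible
factor of $\Delta_{au}$ involves both $j\in I'$ and $l\in J'$. This is a
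contradiction, and the claim follows.

So no $k$-side contains $l$, and any two splits at other indices have $j$-sides
sharing $j$ and $l$. Hence the situation of (a) cannot occur with $j$ and $k$
exchanged. By (b) a $k$-side of least size has two elements, and by (c) some split
is short at $k$.
\end{proof}

\section{Closing the cycle}\label{sec:end}

One direction of Theorem~\ref{th:main} is Proposition~\ref{prop:if}. We now finish
the other.

\subsection{Six or more variables}

Keep the assumptions of Section~\ref{sec:pairs}. We must show that $f$ is an
additive cycle. In any expression~\eqref{eq:local},
\begin{equation}\label{eq:coprime}
\text{$\beta$ is coprime to $\delta$ and has no factor with support $\{l\}$.}
\end{equation}
Otherwise $f$ would be reducible, or $J$ would give a cut of $f\sm e$.

\begin{lemma}\label{lem:red}
In Proposition~\ref{prop:local}, the form $g$ is reducible.
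\end{lemma}

\begin{proof}
Note first that if $g$ is reducible we may take $g=z_jz_a$, and then
$f|_{x_e=\infty}$ is reducible. Now suppose $g$ is irreducible, and take
$g=x_j-x_a$. With $\beta'=\beta-(x_e-x_l)\delta$ we also have
$$f=(x_a-x_l)(x_j-x_e)\,\delta+(x_j-x_a)\,\beta'.$$

Every $f|_{x_j=c}$ is irreducible. Otherwise it has an irreducible factor not
involving $a$, which divides both $(c-x_e)(c-x_l)\delta$ and $(c-x_e)\beta$.
By~\eqref{eq:coprime} the factor is $c-x_e$. Then $X$ contains $\{x_j=x_e=c\}$,
which is impossible because $ej$ lies in a balanced graph.

By Lemma~\ref{lem:nbd}, every pair in $N\sm j$ is a neighborhood of $j$, and parity
is linear, so every $u\ne j$ lies in an odd pair at $j$. Apply
Proposition~\ref{prop:local} to $j$ and $u\in J$. By the first remark its form $g$
is irreducible. So for some index $w$, the form $f$ vanishes identically on a curve
$C$ in the coordinates $j,u,w$, each of which has degree one on $C$.

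If $w=a$, then $x_j\ne x_a$ on $C$, since $\delta$ does not vanish there. Hence
$\beta$ vanishes both on $x_e=x_a(x_u)$ and on $x_l=x_j(x_u)$, which is too much for
degree one in $x_u$. So $w\ne a$. Setting $x_a=x_j,x_e,x_l$ in turn shows that
$$(x_j-x_e)(x_j-x_l)\delta=(x_j-x_e)\beta=(x_j-x_l)\beta'=0\quad\text{on }C.$$
If $w\in J$, then $\beta$ and $\delta$ have a common factor. So either $w=e$ and
$\{e,u\}$ is a block of $\beta'$, or $w=l$ and $\{l,u\}$ is a block of $\beta$.

Since $|J|\ge2$, there are $u\ne v$ such that $\{e,u\}$ is a block of $\beta'$ and
$\{l,v\}$ is a block of $\beta$. The forms $\beta,\beta'$ agree at $x_l=x_e$, so the
factor of $\beta'$ on $\{e,u\}$ also divides $\beta$. It then divides
$(x_e-x_l)\delta$, which is absurd.
\end{proof}

Call $(e,j,a,l)$ a \emph{link} if in suitable coordinates
\begin{equation}\label{eq:link}
f=(x_a-x_e)(x_j-x_l)\,\delta(J)+z_jz_a\,\beta(e,l,J).
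\end{equation}
The reverse of a link is a link. We have shown that whenever $j$ lies in an odd pair
at $e$, some link begins with $e,j$.

\begin{lemma}\label{lem:link}
If $(e,j,a,l)$ is a link, the only odd pair at $j$ is $\{e,a\}$.
\end{lemma}

\begin{proof}
An odd pair lies in a block of $f|_{x_j=\infty}=(x_a-x_e)z_l\delta$. Suppose one
contains $u\in J$, and take a link $(j,u,w,l')$, with $\delta'$ in the role of
$\delta$. For some $c$, the form $f|_{x_u=c}$ is the product of an irreducible form
on $\{j,w\}$, a form on $\{l'\}$, and $\delta'$. Setting $x_j=\infty$ in this
product shows that $x_a-x_e$ divides $\delta'$. By~\eqref{eq:link}, $\beta$ vanishes
at $x_u=c$, and hence $w=l$. The second link also shows that $\delta'$ divides
$f|_{x_l=c'}$ for some $c'$. So $x_a-x_e$ divides that form, and $\beta$ vanishes at
$x_l=c'$. This contradicts~\eqref{eq:coprime}.
\end{proof}

Given a link $(e,j,a,l)$, the lemma provides a link $(j,a,w,l')$. Applied to this
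one and to the reverse of the first, it gives $w=l$. So links extend in both
directions. Every index therefore has a unique odd pair. Joining each index to the
members of its odd pair gives a disjoint union of cycles, each of length at least
four, on which any four consecutive indices form a link.

We next choose common coordinates. In~\eqref{eq:link}, $\infty$ is the only value of
$x_a$ at which $\{j,l\}$ is a block. At a finite value $c$ the complementary factor
would be $(c-x_e)\delta$, and $\delta$ would divide $\beta$. Thus every variable has
one distinguished value, at which its two neighbors form a block.
In~\eqref{eq:link} it is $\infty$ for $x_j$ and $x_a$. Let $c$ be its value for
$x_l$. The next link $(j,a,l,l')$ has the same factor $x_j-x_l$ at the distinguished
value of $x_a$, and it shows that $f$ vanishes on $x_j=x_l=c$.
By~\eqref{eq:coprime}, $c=\infty$. The same holds for $x_e$.

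Move all distinguished values to $\infty$. The four coordinates of each link then
differ from the common ones by affine maps, so
$$\partial_if=\ell_i\,\delta_i,$$
where $\ell_i$ is an affine function of the two neighbors of $i$ with both
coefficients nonzero. The polynomial $\delta_i$ does not contain $x_i$, and
by~\eqref{eq:link} the $\delta_i$ of neighbors are proportional. So along a cycle
$C$ they are all proportional to one polynomial $\delta$ containing no variable of
$C$. Integrating gives $f=\delta\,Q_C+\beta_0$, where $Q_C$ has the
shape~\eqref{eq:Agen} on $C$ and $\beta_0$ contains no variable of $C$. Thus $C$ is
a module. Since $f$ is prime there is no second cycle, and $f$ has the
shape~\eqref{eq:Agen}. If $n$ were even, the second construction in
Proposition~\ref{prop:if} would make $f$ determinantal. So $n$ is odd and $f$ is
equivalent to an additive cycle.

\subsection{Five variables}

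Let $f$ be any obstruction on $\Z/5$. An odd graph on five vertices with even,
positive degrees is either the complement of a triangle or a $5$-cycle.
By~\eqref{eq:span}, one of these is balanced.

\subsubsection*{The complement of a triangle}

Let the triangle be $234$. By (D2), every irreducible factor of $\Delta_{01}$ has
support of even size, so $\Delta_{01}=q_{23}q_{34}q_{42}$ with the indicated
supports. On the surface $q_{23}=0$, with coordinates $x_2,x_4$, the form $f$ factors
as $c\,u(x_0)\,v(x_1)$. Here $c$ and the coefficients of $u,v$ are polynomials on
the surface, and $u,v$ are primitive. The free variable $x_4$ occurs in exactly one
of $c,u,v$. The component $\{q_{23}=v=0\}$ of $E_0$ has the edges $12,13$, and it
has $24,34$ if $x_4$ occurs in $v$.

The free variable cannot occur in $v$ on two of the three surfaces. If it did for
$q_{23}$ and $q_{34}$, the triangle $124$ would be orthogonal to all components of
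$E_0$, against~\eqref{eq:span}. The same holds for $u$. So on one surface, say
$q_{23}=0$, it occurs in $c$, and $f$ vanishes identically on a curve in that
surface. Since $\Delta_{01}$ vanishes to second order there, the curve lies on a
second surface, say $q_{34}=0$. Take $q_{23}=x_2-x_3$ and $q_{34}=x_3-x_4$. The
curve is the diagonal, so
$$f=q_{34}\,A(0,1,2)+q_{23}\,B(0,1,4).$$
View $A,B$ as $2\times2$ matrices in $x_0,x_1$. Since $q_{23}q_{34}$ divides
$\Delta_{01}$, both are singular. Write $A=A_0(x_0)A_1(x_1)$ and
$B=B_0(x_0)B_1(x_1)$, with $x_2$ in one factor of $A$ and $x_4$ in one factor of
$B$. Then $q_{42}=\pm[A_0,B_0][A_1,B_1]$ is irreducible. After exchanging $0$ and
$1$ if necessary, $A_1$ and $B_1$ are irreducible forms on $\{1,2\}$ and $\{1,4\}$,
and $A_0,B_0$ are independent forms in $x_0$. So $f$ is equivalent to a
multiplicative cycle.

\subsubsection*{The $5$-cycle}

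Let the cycle be $01234$. Each component of $E_0$ contains none or two of the edges
$12,23,34$. So there are three single components $A\ni12,23$, $B\ni23,34$ and
$D\ni12,34$. By (D1), $24\in D$. If $A$ were not a cylinder in direction $4$, then
$24\in A$, and the triangle $234$ would contradict~\eqref{eq:span}. By symmetry, for
every $i$ the form $f$ vanishes identically on a curve $C_i$ in the coordinates
$i-1,i,i+1$, on which $x_{i\pm1}$ have degree one and $x_i$ has degree at most one.

Suppose $x_2$ is not constant on $C_2$. Making $C_2$ the diagonal, we have
$$f=(x_1-x_2)\,\beta(3,4,0)+(x_2-x_3)\,\delta(1,4,0).$$
Restrict to $C_3$ and set $x_1=x_2$. Either $\{1,4\}$ is a block of $\delta$, or
$x_2=x_3$ on $C_3$ and $\{3,4\}$ is a block of $\beta$. In the same way $C_1$ shows
that $\{3,0\}$ is a block of $\beta$ or $\{1,0\}$ is a block of $\delta$. The two
compatible choices give $f\sm2$ the cut $(\{1,4\},\{3,0\})$ or $(\{3,4\},\{1,0\})$,
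against Proposition~\ref{prop:prime}.

So $x_i$ is constant on $C_i$ for every $i$; move these constants to $\infty$. Then
$$\partial_if=g_i(i-1,i+1)\;r_i(i-2,i+2),$$
with $g_i$ irreducible. Computing the nonzero form $\partial_1\partial_2f$ in both
orders shows that $r_1$ and $r_2$ are reducible and have the same factor in $x_4$.
By symmetry, for each $i$ a form $m_i(x_i)$ divides $\partial_{i-2}f$ and
$\partial_{i+2}f$. After translations, $m_i$ is $x_i$ or $z_i$.

If $m_i=x_i$, every monomial of $f$ containing $x_{i\pm2}$ contains $x_i$. If
$m_i=z_i$, no such monomial does. So $m_i=x_i$ and $m_{i+2}=z_{i+2}$ would remove
$x_{i+2}$ from $f$. Hence all $m_i$ are of the same kind. If all are $x_i$, then
$f=c\,x_0x_1x_2x_3x_4+c'$, and the $g_i$ would be reducible. So all are $z_i$, and
$f$ has the shape~\eqref{eq:Agen}. This completes the proof of
Theorem~\ref{th:main}. \qed

\end{document}
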